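\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\bs}{\backslash}
\newcommand{\OF}{{\mathfrak o}}
\newcommand{\N}{{\mathfrak N}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\B}{{\mathfrak B}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\osc}{{\rm osc}}
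\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title{Test vectors mod $p$ and nonvanishing of central $L$-values\\ in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nonvanishing theorem of Cornut and Vatsal for anticyclotomic twists of a Hilbert modular form holds beyond a conductor which does not depend on the weight. We obtain the same uniformity for twists by class group characters, when the primes above a fixed auxiliary prime are inert. In a generic congruence class of forms we prove more: apart from finitely many characters in the tower, no form of any weight has a vanishing twist. The proofs rest on a bound for the level of a $p$-adic toric test vector modulo $p$.
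\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Global results}

Let $F$ be a totally real field of degree $d$, let $L/F$ be a totally imaginary quadratic extension, and let $\eta$ be its quadratic character. Throughout, $\pi$ is the cuspidal representation of $\PGL_2(\A_F)$ generated by a holomorphic Hilbert newform of weight $2\mathbf k=(2k_v)_{v|\infty}$, and $\Omega$ is a character of $\A_L^\times/L^\times\A_F^\times$. For $v|\infty$ write $\Omega_v(z)=(z/\bar z)^{m_v}$. We call the pair $(\pi,\Omega)$ \emph{definite} if
\[ |m_v|<k_v \ \text{ for all } v|\infty \qquad\text{and}\qquad \epsilon(1/2,\pi_L\otimes\Omega)=+1 . \]
By Waldspurger's formula \cite{Wa}, the vanishing of $L(1/2,\pi_L\otimes\Omega)$ is then decided by a toric period on a totally definite quaternion algebra.

The classical nonvanishing theorems for these values are of two kinds. In the first, $\Omega$ is fixed and an average over $\pi$ produces some form with a nonzero value. File, Martin and Pitale \cite{FMP} obtain results of this kind, including nonvanishing mod $p$, from local test vectors and an exact average value formula. In the second, $\pi$ is fixed and $\Omega$ varies. Vatsal \cite{Va2,Va3} and Cornut--Vatsal \cite{CV2} prove nonvanishing once the conductor of $\Omega$ is a high enough power of a prime, as Mazur had conjectured. Michel and Venkatesh \cite{MV} prove it for some class group character once the discriminant of $L$ is large enough.

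In results of the second kind the meaning of ``large enough'' depends on $\pi$. This is to be expected of an equidistribution argument. A form of weight $2\mathbf k$ is a function on a union of products of spheres which oscillates at scale $1/k_v$, and a fixed set of CM points does not resolve that scale. The arguments mod $p$ in \cite{CH,Hu} require $p$ to exceed the weight minus two. Our first result is that the threshold is nevertheless independent of the weight.

Fix a prime $\fl$ of $F$ of residue characteristic $\ell$. Let $\Gamma\cong\Z_\ell^{[F_\fl:\Q_\ell]}$ be the Galois group of the maximal torsion-free anticyclotomic extension of $L$ unramified outside $\fl$. Let $c(\cdot)$ denote the exponent of a conductor.

\begin{theorem}\label{thm-vert}
Fix $L/F$, $\fl$, an ideal $\N$ of $F$ and an integer $r\ge1$. There is an integer $n_0$ with the following property. Let $(\pi,\Omega)$ be a definite pair, \emph{of any weight}, such that $\pi\not\cong\pi\otimes\eta$, the conductor of $\pi$ divides $\N$, and that of $\Omega$ divides $\N\fl^\infty$. If $n=c(\Omega_\fl)\ge n_0$, then
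\[ L(1/2,\pi_L\otimes\Omega\chi)\ne0 \]
for some character $\chi$ of $\Gamma$ of conductor dividing $\fl^{n-r}$.
\end{theorem}

There is no condition on the joint ramification of $\pi$, $\Omega$ and $L$. In fact we prove more (Theorem \ref{thm-vert-p}): both $\pi$ and $\Omega$ may also be arbitrarily deeply ramified at an auxiliary prime. Forms with complex multiplication by $L$ must be excluded, since their $L$-functions can split into two factors of sign $-1$.

When $F_\fl=\Q_\ell$, the characters $\Omega\chi$ are Galois conjugates of $\Omega$. This gives a uniform version of Mazur's conjecture. Let $\Q(\pi)$ be the field of rationality of $\pi$.

\begin{corollary}\label{cor-mazur}
Suppose $F_\fl=\Q_\ell$, and fix $\N$ and $B\ge1$. There is an integer $n_0$ such that $L(1/2,\pi_L\otimes\Omega)\neq0$ for all pairs as in Theorem \ref{thm-vert} for which $\Omega$ has finite order, $c(\Omega_\fl)\ge n_0$ and $[\Q(\pi)\cap\Q(\mu_{\ell^\infty}):\Q]\le B$.
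\end{corollary}

The same uniformity holds when the field $L$ varies.

\begin{theorem}\label{thm-hor}
Fix $F$, $\N$ and a prime $p\ge5$ which is prime to $\N$ and splits completely in $F$. Consider the totally imaginary quadratic extensions $L/F$ in which all primes above $p$ are inert. All but finitely many of them have the following property. For every $\pi$ of conductor dividing $\N$, \emph{of any weight}, with $\epsilon(1/2,\pi_L)=+1$, there is a character $\Omega$ of $\mathrm{Pic}(\OF_L)/\mathrm{Pic}(\OF_F)$ with $L(1/2,\pi_L\otimes\Omega)\ne0$.
\end{theorem}

Inside a generic congruence class we can remove the condition on $\Q(\pi)$ from Corollary \ref{cor-mazur}, and obtain nonvanishing mod $p$ for every form at once. Let $p\ge7$ split completely in $F$, with all primes above it inert in $L$. Fix an isomorphism $\C\cong\bar\Q_p$. Let $\rho_\pi$ be the $p$-adic Galois representation of $\pi$, normalized to have cyclotomic determinant, and let $\omega$ be the mod $p$ cyclotomic character. Let $\bar\rho$ be the reduction of some $\rho_\pi$, and let $\N$ be its prime-to-$p$ conductor. We assume the following.
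\begin{enumerate}
\item[(H1)] The image of $\bar\rho$ contains $\SL_2(\F_p)$.
\item[(H2)] $\N=\N_0\N_1$, where $\N_1$ is a product of primes split in $L$, and $\N_0$ is a product of distinct inert primes whose number has the parity of $d$. For $v|\N$ we have $H^0(F_v,\mathrm{ad}^0\bar\rho(1))=0$.
\item[(H3)] For $v|p$, the local representation $\bar\rho_v$ is either irreducible or a nonsplit extension of two characters whose ratio is not $\omega^{\pm1}$.
\end{enumerate}
Let $\mathcal F(\bar\rho)$ be the set of all $\pi$, of all weights, such that $\bar\rho_\pi\cong\bar\rho$ and the conductor of $\pi$ is $\N\prod_{v|p}v^{2c_v}$ for some $c_v\ge0$.

\begin{theorem}\label{thm-all}
Assume (H1)--(H3), and let $\fl\nmid p\N$ satisfy $F_\fl=\Q_\ell$. Then for all but finitely many finite order characters $\Omega$ unramified outside $\fl$,
\[ L(1/2,\pi_L\otimes\Omega)\ne0\qquad\text{for \emph{every} }\pi\in\mathcal F(\bar\rho). \]
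Moreover, the normalized periods $P(\pi,\Omega)$ of \eqref{eq-period} are all $p$-adic units.
\end{theorem}

So each of these characters defines a family of $L$-functions, of unbounded weight and level, with no central zero at all. For example, let $E/\Q$ be a semistable elliptic curve and $p$ a large supersingular prime. Then $E[p]$ satisfies the hypotheses for every $L$ in which $p$ and one bad prime are inert and the other bad primes split.

The proof also shows that $\mathcal F(\bar\rho)$ falls into at most $2^d$ classes, within each of which the functions $\Omega\mapsto P(\pi,\Omega)$ agree mod $p$ up to a unit. If $\pi$ is unramified at $p$, its class is given by the parities of the $k_v$. This extends congruences of Vatsal's type \cite{Va1} to forms of different weights and arbitrary slope.

We expect that the condition on $\Q(\pi)$ can be dropped from Corollary \ref{cor-mazur} in general, but we prove this only in the setting of Theorem \ref{thm-all}. We do not treat central derivatives. For quadratic twists of level one forms, results uniform in the weight have recently been obtained using modular forms mod $2$; see \cite{Pr}.

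\subsection{Local results}

In \cite{FMP} the problem is to find a test vector which is fixed by a compact group depending only on ramification data. Here the weight is moved from the infinite places to $p$, and we ask for the analogous property after reduction mod $p$.

Let $p\ge5$ and $G=\PGL_2(\Q_p)$. Let $K=\PGL_2(\Z_p)$, with principal congruence subgroups $K_n$. Let $T\subset K$ be the unramified torus of matrices $\mat{a}{b}{ub}{a}$, where $u$ is a nonsquare unit. Put $T_n=T\cap K_n$ and $j=\mat{-1}{0}{0}{1}$, so $j$ normalizes $T$. For a representation $W$ and a sign $\varepsilon$, let $W^{T,\varepsilon}$ be the $\varepsilon$-eigenspace of $j$ on $W^T$.

\begin{theorem}\label{thm-sign}
Let $\tau$ be an absolutely irreducible smooth mod $p$ representation of $G$. Then $\tau^{T_1}$ is finite dimensional. If $\tau$ is supersingular, then $\dim\tau^{T,\varepsilon}\le1$ for each sign $\varepsilon$.
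\end{theorem}

The restriction of $\tau$ to $T$ was studied by Morra \cite{Mo}, to whom the finiteness is due; see also \cite{CW}. We give a short proof which keeps track of the sign. The sign is a counterpart of the local sign decomposition in Galois cohomology due to Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}, which suggested Theorem \ref{thm-all}.

The blocks $\B$ of mod $p$ representations of $G$, and the maximal ideals $\m_\B$ of their centers, are recalled in Section \ref{sec-blocks}.

\begin{theorem}\label{thm-level}
For each block $\B$ and each $a\ge1$ there is an integer $e$ such that $W^{T_1}\subset W^{K_e}$ for every representation $W$ in $\B$ killed by $\m_\B^a$.
\end{theorem}

It follows that the toric test vectors of all weights reduce to functions on one finite set (Proposition \ref{prop-smooth}). CM points need only be equidistributed in that set.

\subsection{Outline}

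Section \ref{sec-local} is local. Section \ref{sec-padic} passes to $p$-adic automorphic forms. Theorems \ref{thm-vert} and \ref{thm-hor} are proved in Section \ref{sec-unif}, and Theorem \ref{thm-all} in Section \ref{sec-all}.

\section{Test vectors mod $p$}\label{sec-local}

Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with residue field $k\supset\F_{p^2}$. We have $T=C\times T_1$, with $C$ cyclic of order $p+1$ and $T_1\cong\Z_p$. Fix a generator $\gamma$ of $T_1$. Conjugation by $j$ inverts $T$.

\subsection{Non-supersingular representations}

Let $B$ be the upper triangular subgroup. Then $G=BT$ and $B\cap T=1$, so $\Ind_B^G(\chi\otimes\chi^{-1})$ restricts to $C^\infty(T,k)$. Its $T_1$-invariants have dimension $p+1$. Since $j\in B$,
\begin{equation}\label{eq-ps}
\Ind_B^G(\chi\otimes\chi^{-1})^T \text{ is a line on which $j$ acts by } \chi(-1).
\end{equation}
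By \cite{BL}, the other non-supersingular irreducible representations are characters and twists of the Steinberg representation. They have finite dimensional $T_1$-invariants because $H^1(T_1,k)$ is a line.

\subsection{Supersingular representations}

By \cite{BL,Br}, a supersingular $\tau$ fits into an exact sequence
\[ 0\to I\xrightarrow{\ \cT\ }I\to\tau\to0,\qquad I=\text{c-}\Ind_K^G\sigma, \]
where $\sigma$ is an irreducible representation of $\PGL_2(\F_p)$ and $\cT$ is the Hecke operator. Write $I=\bigoplus_x\sigma_x$, the sum being over the vertices of the tree. For adjacent vertices $x,y$, let $N_{xy}$ be the unipotent subgroup fixing $y$ in the copy of $\PGL_2(\F_p)$ at $x$. The component of $\cT$ from $x$ to $y$ is a composite
\[ \sigma_x\twoheadrightarrow(\sigma_x)_{N_{xy}}\cong\sigma_y^{N_{yx}}\hookrightarrow\sigma_y , \]
and the middle terms are lines. If $N\ne N'$ are unipotent subgroups, then
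\begin{equation}\label{eq-opp}
\sigma^N\to\sigma_{N'}\ \text{ is an isomorphism.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-sign}]
It remains to treat supersingular $\tau$. Let $S_n$ be the sphere of radius $n$ about the vertex fixed by $K$, and put $I_n=\bigoplus_{x\in S_n}\sigma_x$. Write $\cT=\cT^++\cT^-$ with $\cT^\pm I_n\subset I_{n\pm1}$. Fix a character $\theta$ of $T/T_1$. Let $H_n$ and $H_n'$ be the largest subspace and the largest quotient of $I_n$ on which $T$ acts by $\theta$.

For $n\ge1$, the group $T$ is transitive on $S_n$ with stabilizer $T_n$. Let $x\in S_n$, and let $y$ be its neighbor in $S_{n-1}$. The pro-$p$ group $T_n$ fixes $y$ and permutes the other neighbors of $x$ transitively, so it acts on $\sigma_x$ through $N_{xy}$. Hence
\[ H_n\cong\sigma_x^{N_{xy}},\qquad H'_n\cong(\sigma_x)_{N_{xy}}\qquad(n\ge1). \]
By \eqref{eq-opp}, the maps $\cT^+:H_n\to H_{n+1}$ and $\cT^-:H'_{n+1}\to H'_n$ are isomorphisms for $n\ge1$. For $n=0$ the first is injective and the second is surjective, because $\sigma$ is irreducible under $K$. Also $H_0\cong H_0'$.

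Let $\nu\in\{0,1\}$ be the least index with $H_\nu\ne0$. By induction on $n$, the cokernel of $\cT$ on $\bigoplus H_n$ is spanned by $H_\nu$. Suppose a nonzero $h\in\bigoplus H'_n$ has its lowest nonzero component in degree $n>\nu$. Then $\cT h$ has a nonzero component in degree $n-1$. So the kernel of $\cT$ on $\bigoplus H_n'$ injects into $H'_\nu$. The snake lemma for $\gamma-1$, followed by projection to the $\theta$-part for $C$, gives an exact sequence
\begin{equation}\label{eq-snake}
0\to\mathrm{coker}\Big(\cT\,\Big|\,\bigoplus H_n\Big)\to\tau^{T=\theta}\xrightarrow{\ \partial\ }\ker\Big(\cT\,\Big|\,\bigoplus H'_n\Big).
\end{equation}
The outer terms have dimension at most one. Hence $\dim\tau^{T_1}\le2(p+1)$.

Now take $\theta=1$. The involution $j$ fixes a vertex $x\in S_1$. The torus of a Borel subgroup of $\PGL_2(\F_p)$ acts on $\sigma^N$ and on $\sigma_N$ by inverse characters. So $j$ acts on $H_1$ and $H_1'$ by the same sign $\varepsilon_0$. It therefore acts by $\varepsilon_0$ on every $H_n$ and $H_n'$.

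Let $w\in\tau^T$ have the $C$-invariant lift $\tilde w\in I$, and write $(\gamma-1)\tilde w=\cT h$. Then $\partial w$ is the class of $h$. From
\[ (\gamma-1)j\tilde w=-j\gamma^{-1}(\gamma-1)\tilde w \]
we get $\partial(jw)=-j\,\partial w$. So $j$ acts by $\varepsilon_0$ on $\ker\partial$ and by $-\varepsilon_0$ on $\tau^T/\ker\partial$.
\end{proof}

\subsection{Blocks}\label{sec-blocks}

We recall results of Pa\v sk\=unas \cite[\S\S1.1, 1.2]{Pa2}. The category of smooth, locally finite $\cO$-torsion representations of $G$ is a product of blocks. After enlarging $\cO$, a block $\B$ corresponds to a semisimple two-dimensional mod $p$ representation of $\Gal(\bar\Q_p/\Q_p)$ with determinant $\omega$.

The center of $\B$ is the universal deformation ring $R_\B$, with cyclotomic determinant, of the trace of that representation. Let $\m_\B$ be its maximal ideal. The block has finitely many irreducible objects $\tau$. If $J_\tau$ denotes the injective envelope of $\tau$, then $\mathrm{End}(\bigoplus J_\tau)$ is finite over $R_\B$. Hence $J_\tau[\m_\B^a]$ has finite length for every $a$.

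\begin{proof}[Proof of Theorem \ref{thm-level}]
By Theorem \ref{thm-sign}, the set $J_\tau[\m_\B^a]^{T_1}$ is finite. It consists of smooth vectors, so some $K_e$ fixes it for all $\tau$ in $\B$. The representation $W$ embeds in the injective envelope of its socle, and hence in a direct sum of copies of the $J_\tau[\m_\B^a]$.
\end{proof}

Call $\B$ \emph{generic} if its Galois representation is irreducible, or is $\chi_1\oplus\chi_2$ with $\chi_1/\chi_2\ne\omega^{\pm1}$. In the first case $\B$ has a single irreducible object $\tau$, which is supersingular, and $J_\tau[\m_\B]=\tau$. In the second case its irreducible objects are $\tau_i=\Ind_B^G(\chi_i\otimes\chi_i^{-1})$ for $i=1,2$, and $J_{\tau_i}[\m_\B]$ has length two, with constituents $\tau_1$ and $\tau_2$ \cite[\S\S1.2, 6, 8]{Pa2}. Since $\chi_1\chi_2=\omega$,
\begin{equation}\label{eq-odd}
\chi_1(-1)=-\chi_2(-1).
\end{equation}

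\begin{lemma}\label{lem-A}
Let $\tau$ be an irreducible object of a generic block $\B$. Let $0\ne v_0\in\tau$, and let $\varepsilon$ be a sign. There is an element $A\in k[G]$ with the following property. Suppose $W$ lies in $\B$, is killed by $\m_\B$, and has $\tau$-isotypic socle. Then $A$ is injective on $W^{T,\varepsilon}$, and the annihilator of $v_0$ in $k[K]$ kills $AW^{T,\varepsilon}$.
\end{lemma}

\begin{proof}
Put $J=J_\tau[\m_\B]$. By Theorem \ref{thm-sign}, or by \eqref{eq-ps} and \eqref{eq-odd}, we have $\dim J^{T,\varepsilon}\le1$. If this space is zero, take $A=0$. If it is spanned by $w\neq0$, then $k[G]w$ contains the socle $\tau$, and we choose $A$ with $Aw=v_0$. The lemma follows because $W$ embeds in a direct sum of copies of $J$.
\end{proof}

\section{$p$-adic automorphic forms}\label{sec-padic}

We now change to global notation. Let $p\ge5$ split completely in $F$, and let $D/F$ be a totally definite quaternion algebra which is split above $p$. Put $G=D^\times/F^\times$ and $X=G(F)\bs G(\A_f)$, where $\A_f$ is the ring of finite ad\`eles of $F$. Let $G^1\subset G(\A_f)$ be the image of the elements of reduced norm one.

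For $v|p$, identify $G(F_v)$ with $\PGL_2(\Q_p)$. Let $K_p$, $K_{p,e}$ and $T_p$ be the products over $v|p$ of the groups $K$, $K_e$ and $T$ of Section \ref{sec-local}. Note that $K_{p,1}\subset G^1$.

\subsection{Local-global compatibility}

Fix a compact open subgroup $U^p=\prod_{v\nmid p}U_v$ of $G(\A_f^p)$. Let $\cA(M)$ be the space of continuous functions $X/U^p\to M$. Let $\cE(M)$ be the subspace of $G^1$-invariant functions, which is the space of functions on a finite set.

Let $\TT$ be the completed $\cO$-algebra generated by the spherical Hecke operators on $\cA(\cO)$ outside a finite set of places. It has finitely many maximal ideals, and we enlarge $\cO$ so that all their residue fields are $k$. The algebra $\TT$ carries a two-dimensional pseudocharacter of $\Gal(\bar F/F)$. So a maximal ideal $\m$ and a place $v|p$ determine a block $\B$ and a local homomorphism $R_\B\to\TT_\m$.

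\begin{proposition}\label{prop-lg}
As a representation of $G(F_v)$, the space $\cA(k)_\m$ lies in $\B$, and $R_\B$ acts on it through $R_\B\to\TT_\m$.
\end{proposition}

\begin{proof}
This is due to Pan \cite[\S3.5]{Pan} and Pa\v sk\=unas \cite[\S5]{Pa3}. We recall the argument, which applies to every $D$ and $\m$.

It suffices to treat a fixed finite level at the other places above $p$. We then have an admissible unitary Banach representation of $G(F_v)$, in which the functions that are polynomial on cosets of $\PGL_2(\Z_p)$ are dense. These functions lie in a sum of Hecke eigenspaces $\pi_v\otimes W_v$, with $\pi_v$ unramified and $W_v$ algebraic. The universal unitary completion of $\pi_v\otimes W_v$ is determined in \cite{BB,BE,Pa1}. By \cite[\S1.1]{Pa2}, it lies in the block of $\bar\rho_{\pi,v}$, and the center acts on it through the trace of $\rho_{\pi,v}$. Thus the two continuous actions agree on a dense subspace.
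\end{proof}

\subsection{A bound for the level}

Consider a continuous function $\Phi$ on $X$ with values in a finite extension of $\Q_p$. Its reduction mod $p$ may factor through the reduced norm. For this reason we measure $\Phi$ by
\[ \osc(\Phi)=\max\{|\Phi(xh)-\Phi(x)|: x\in X,\ h\in G^1\}. \]

\begin{proposition}\label{prop-smooth}
There is an integer $e$, depending only on $D$, $p$ and $U^p$, with the following property. Let $\Phi$ be a sum of at most two Hecke eigenfunctions on $X/U^p$. Assume that $\Phi$ is an eigenvector for $T_p$ and that $\osc(\Phi)>0$. Then
\[ |\Phi(xu)-\Phi(x)|<\osc(\Phi)\qquad\text{for all }x\in X,\ u\in K_{p,e}. \]
\end{proposition}

\begin{proof}
Let $\Phi$ take values in $E\supset\cO$, with residue field $k_E$, and scale it so that $\osc(\Phi)=1$. Choose $\Phi_0\in\cE(E)$ agreeing with $\Phi$ at one point of each $G^1U^p$-orbit. Then $\Phi_1=\Phi-\Phi_0$ lies in $\cA(\cO_E)$. Put $W=\cA(k)/\cE(k)$, and let $w\in W\otimes k_E$ be the image of $\Phi_1$.

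The module $\cA(\cO_E)/\cE(\cO_E)$ injects into $\cA(E)/\cE(E)$. So $w$ satisfies the reductions of the eigenvalue equations satisfied by $\Phi$. Thus $w$ is killed by the square of the radical of $\TT$, and it is fixed by the pro-$p$ part of $T_p$. By Proposition \ref{prop-lg}, Theorem \ref{thm-level} with $a=2$ applies to each of the finitely many spaces $W[\m^2]$, at each $v|p$. Hence $w$ is fixed by $K_{p,e'}$, for some $e'\ge1$ independent of $\Phi$.

The group $K_{p,e'}$ acts trivially on $\cE(k_E)$. Therefore $u\mapsto u\bar\Phi_1-\bar\Phi_1$ is a homomorphism $K_{p,e'}\to\cE(k_E)$. It kills $p$-th powers, and these make up $K_{p,e'+1}$. So we may take $e=e'+1$.
\end{proof}

\subsection{Periods}

Let $L\subset D$, and from now on let $T=L^\times/F^\times\subset G$. Let $\pi'=W\otimes\pi'_f$ be the Jacquet--Langlands transfer of $\pi$. Through $\C\cong\bar\Q_p$, the group $\prod_{v|p}G(F_v)$ acts algebraically on $W$. For $\phi=w\otimes\phi_f$ put
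\[ \hat\phi(g)=(g_pw\otimes\phi_f)(g),\qquad g\in G(\A_f). \]
This is a continuous function on $X$ with values in a finite extension of $\Q_p$. The map $\phi\mapsto\hat\phi$ is injective. It is $G(\A_f)$-equivariant when the places above $p$ act diagonally on $W\otimes\pi'_f$.

Let $\hat\Omega:T(F)\bs T(\A_f)\to\bar\Z_p^\times$ be the $p$-adic avatar of $\Omega$. If $w$ is an $\Omega_\infty$-eigenvector and $g_p=1$, then
\begin{equation}\label{eq-avatar}
\hat\phi(tg)\hat\Omega(t)^{-1}=\phi(tg)\Omega(t)^{-1},\qquad t\in T(\A_f).
\end{equation}
We use Waldspurger's formula \cite{Wa} only in the following form: if $L(1/2,\pi_L\otimes\Omega)=0$, then the integral of \eqref{eq-avatar} over $T(F)\bs T(\A_f)$ is zero.

For a definite pair we take $D$ to be ramified exactly at the places where $\Hom_{L_v^\times}(\pi_v,\Omega_v)=0$. By \cite{Tu,Sa}, this algebra exists, it is totally definite, and $\Hom_{T(F_v)}(\pi'_v,\Omega_v)\ne0$ for all $v$. It is split at a finite place $v$ if $\pi_v$ is unramified, or if $c(\Omega_v)\ge c(\pi_v)$ \cite[Theorems 1.6, 1.7]{FMP}.

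\section{Nonvanishing uniformly in the weight}\label{sec-unif}

\subsection{Test vectors away from $p$}

For finite $v$, let $T_v^c$ be the maximal compact subgroup of $T(F_v)$. It is all of $T(F_v)$ unless $v$ splits in $L$.

\begin{lemma}\label{lem-tame}
Suppose $\Hom_{T(F_v)}(\pi'_v,\Omega_v)\ne0$, and that $c(\pi_v),c(\Omega_v)\le c$. Then $\pi'_v$ contains a nonzero $\Omega_v$-eigenvector for $T_v^c$ which is fixed by an open subgroup depending only on $c$ and on $L_v\subset D_v$.
\end{lemma}

\begin{proof}
An eigenvector exists, by compactness of the torus if $L_v$ is a field and by the Kirillov model otherwise. Apart from principal series there are only finitely many pairs $(\pi_v',\Omega_v|_{T_v^c})$.

For a principal series, induce a character $\xi$ from a Borel subgroup $B$ with $B\cap T(F_v)=1$. As in \cite[\S4.1]{FMP}, take the function $bt\mapsto\xi(b)\Omega_v(t)$ supported on the open set $BT_v^c$. There are open subgroups $B_0\subset\ker\xi$ and $T_0\subset T_v^c\cap\ker\Omega_v$ which depend only on $c$. Any open subgroup which lies in $B_0T_0$ and is normalized by $T_v^c$ fixes our function.
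\end{proof}

At $\fl$ we use a different vector. Let $\OF$ be the ring of integers of $F_\fl$ and $\varpi$ a uniformizer. Write $\OF_{L_\fl}=\OF[\xi_0]$ with $\xi_0^2+b\xi_0+a=0$. Identify $D_\fl$ with $M_2(F_\fl)$ so that $\xi_0=\mat{0}{1}{-a}{-b}$. For $i\ge1$ let $Z_i\subset T(F_\fl)$ be the image of $1+\fl^i\OF_{L_\fl}$. Put $g_n=\mat{\varpi^n}{0}{0}{1}$ and $\mathbf n(x)=\mat{1}{x}{0}{1}$.

Fix $r\ge1$. For $n\ge2r$, the map $x\mapsto z_n(x)=1+\varpi^nx\xi_0$ is an isomorphism $\fl^{-r}/\OF\to Z_{n-r}/Z_n$. As $n\to\infty$,
\begin{equation}\label{eq-unip}
g_n^{-1}z_n(x)g_n=\begin{bmatrix}1&x\\-a\varpi^{2n}x&1-b\varpi^nx\end{bmatrix}\longrightarrow\mathbf n(x)\qquad\text{uniformly for }x\in\fl^{-r}.
\end{equation}
If $c(\Omega_\fl)=n$, then $\psi(x)=\Omega(z_n(x))$ is a \emph{primitive} character of $\fl^{-r}/\OF$, meaning that it is nontrivial on $\fl^{-1}/\OF$. Put
\[ e_\psi=\sum_{x\in\fl^{-r}/\OF}\psi(x)^{-1}\mathbf n(x). \]

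Let $\phi_0\in\pi_\fl$ be the newvector. Then $e_\psi\phi_0\neq0$, because in the Kirillov model $\phi_0$ does not vanish on $\OF^\times$. This vector transforms by $\psi$ under $\mathbf n(\fl^{-r})$. It is fixed by an open subgroup depending only on $r$ and $c(\pi_\fl)$.

\subsection{CM points}

Put $T^c=\prod_{v\ne\fl}T_v^c$ and $\cG=T(F)\bs T(\A_f)/T^c$. Then $\cG\cong\Delta\times\Gamma$ with $\Delta$ finite. Fix a set $R\subset T(\A_f)$ of representatives for $\Delta$, with $1\in R$. The function $\eta\circ\nr$ is well defined on $X$, and we put
\[ X_n=\{x\in X:\eta(\nr\,x)=\eta(\nr\,g_n)\}. \]
By class field theory, $X_n$ is the image of $T(\A_f)g_nG^1$.

\begin{lemma}\label{lem-cv}
Let $U\subset G(\A_f)$ be compact open. For all large $n$ the following holds. Let $M$ be a $\bar\Z_p$-module, let $\Psi:X/U\to M$ be a function, and let $c_\delta\in\bar\Z_p$ for $\delta\in R$, with $c_1=1$. If
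\[ \sum_{\delta\in R}c_\delta\Psi(\delta sg_n)=0\qquad\text{for all }s\in T(\A_f), \]
then $\Psi(xh)=\Psi(x)$ for all $x\in X_n$ and $h\in G^1$.
\end{lemma}

\begin{proof}
We first check that the elements of $R$ are distinct modulo $T(F)T(\A_f^\fl)$. Suppose $t\in T(\A_f^\fl)$ has finite order in $\cG$, say $t^N\in\alpha T^c$ with $\alpha\in T(F)$. The component at $\fl$ shows that $\alpha=1$. Since $T(\A_f^\fl)/T^c$ is torsion free, $t\in T^c$, as required.

For such a set $R$, Cornut and Vatsal \cite[Corollary 2.10]{CV1} deduce the following from Ratner's theorem. For all but finitely many $n$, the image of
\[ T(\A_f)\to(X/U)^R,\qquad s\mapsto(\delta sg_n)_{\delta\in R}, \]
contains every tuple $(\delta sg_nh_\delta)_\delta$ with $s\in T(\A_f)$ and $h_\delta\in G^1$. Apply our hypothesis to the tuple with all $h_\delta=1$, and to the tuple in which only $h_1$ is changed to $h$. Subtracting gives $\Psi(sg_nh)=\Psi(sg_n)$.
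\end{proof}

\subsection{Proofs}

Let $p\ge5$ be prime to $\N\fl$ and split completely in $F$, with all primes above it inert in $L$. Such primes exist: take the Frobenius in the Galois closure of $L$ to be complex conjugation. Theorem \ref{thm-vert} is therefore contained in the next result.

\begin{theorem}\label{thm-vert-p}
Theorem \ref{thm-vert} remains true if the conductors of $\pi$ and $\Omega$ are allowed to divide $\N p^\infty$ and $\N p^\infty\fl^\infty$ respectively, provided that $\Hom_{L_v^\times}(\pi_v,\Omega_v)\ne0$ for $v|p$.
\end{theorem}

\begin{proof}
Once $n$ exceeds the exponent of $\fl$ in $\N$, the algebra $D$ is split at $\fl$, above $p$, and at all finite places prime to $\N$. There are finitely many such algebras. So we may fix $D$ and the embedding of $L$, and arrange that $\prod_{v|p}T(F_v)=T_p$.

Choose $\phi=\otimes\phi_v\in\pi'$ as follows.
\begin{itemize}
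\item For $v|p\infty$, take an $\Omega_v$-eigenvector.
\item At $\fl$, take $e_\psi\phi_0$.
\item At the other places which divide $\N$ or ramify in $L$, take the vector of Lemma \ref{lem-tame}.
\item Elsewhere, take the spherical vector for a fixed maximal order containing $\OF_L$.
\end{itemize}
Then $\hat\phi$ transforms by $\hat\Omega$ under $T^c$. It is fixed by a group $U^p$ which does not depend on $(\pi,\Omega)$. We shrink $U^p$ so that $\eta\circ\nr$ is trivial on it. Let $e$ be as in Proposition \ref{prop-smooth}, and put $U=U^pK_{p,e}$.

Choose $n_0$ so that for $n\ge n_0$ Lemma \ref{lem-cv} applies to $U$, and the matrix in \eqref{eq-unip} lies in $\mathbf n(x)U_\fl$. For $n\ge n_0$, the function
\[ f(t)=\hat\phi(tg_n)\hat\Omega(t)^{-1} \]
is then well defined on $\cG/Z_{n-r}$.

Suppose that $L(1/2,\pi_L\otimes\Omega\chi)=0$ for all $\chi$ as in the theorem. These $\chi$ are the characters of $\cG/\Delta Z_{n-r}$. By Waldspurger's formula $f$ is orthogonal to all of them, so its sum over each coset of $\Delta$ vanishes. Put $\Phi=\hat\phi\cdot1_{X_n}$. Since $T(\A_f)g_n$ maps into $X_n$, we obtain
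\begin{equation}\label{eq-rel}
\sum_{\delta\in R}\hat\Omega(\delta)^{-1}\Phi(\delta sg_n)=0\qquad\text{for all }s\in T(\A_f).
\end{equation}

The function $\Phi=\frac12(\hat\phi\pm(\eta\circ\nr)\hat\phi)$ is a sum of two Hecke eigenfunctions, and it is an eigenvector for $T_p$. The two systems of eigenvalues differ, because $\pi\not\cong\pi\otimes\eta$. If $\Phi$ were $G^1$-invariant, then $\hat\phi$ would be too, which is impossible since $\pi_\fl$ is infinite dimensional. We may therefore scale $\Phi$ so that $\osc(\Phi)=1$.

Let $M$ be the quotient of $\bar\Q_p$ by the maximal ideal of $\bar\Z_p$, and let $\Psi:X\to M$ be induced by $\Phi$. By Proposition \ref{prop-smooth}, $\Psi$ factors through $X/U$. By \eqref{eq-rel} and Lemma \ref{lem-cv}, $\Psi$ is $G^1$-invariant on $X_n$, and it vanishes elsewhere. Hence $\osc(\Phi)<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-mazur}]
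The characters $\Omega$ in question factor through one group $\Delta_1\times\Z_\ell$, with $\Delta_1$ finite and with quotient $\Z_\ell=\Gamma$. Write $\Omega=\Omega_0\Omega_1$ accordingly. There is an $i_0$ such that, for large $i$, the image of $Z_i$ is $\{1\}\times\ell^{i-i_0}\Z_\ell$. So for large $n$, each $\Omega\chi$ in Theorem \ref{thm-vert} has the form
\begin{equation}\label{eq-conj}
\Omega\chi=\Omega_0\Omega_1^a,\qquad a\equiv1\bmod\ell^r .
\end{equation}

The image of $\Gal(\bar\Q/\Q(\pi)(\mu_{|\Delta_1|}))$ in $\Z_\ell^\times$ has index at most $B|\Delta_1|$. It therefore contains $1+\ell^r\Z_\ell$ for some $r$ independent of $\pi$. With this $r$, the pair $(\pi,\Omega\chi)$ is Galois conjugate to $(\pi,\Omega)$. Vanishing of the central value is invariant under Galois conjugation \cite{Wa}, so the corollary follows from Theorem \ref{thm-vert}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hor}]
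Let $D$ be attached to the pair $(\pi,1)$. There are finitely many possibilities for $D$ and for the algebras $L_v$ with $v|\N$, so we fix them. Choose $\phi=\otimes\phi_v$ as follows. It is $T(F_v)$-invariant for $v|p\infty$, it is given by Lemma \ref{lem-tame} for $v|\N$, and elsewhere it is spherical for a maximal order containing $\OF_L$.

All embeddings of $L_v$ in $D_v$ are conjugate, and so are all maximal orders of $D_v$. Hence there is a $g\in G(\A_f)$ such that $\Phi(x)=\hat\phi(xg^{-1})$ is invariant under $U^pT_p$, where $U^p$ depends neither on $L$ nor on $\pi$. Put $U=U^pK_{p,e}$, with $e$ as in Proposition \ref{prop-smooth}.

The function $t\mapsto\Phi(tg)$ factors through $\mathrm{Pic}(\OF_L)/\mathrm{Pic}(\OF_F)$. If all the central values vanish, then this function is zero.

By Duke's theorem over $F$ (see \cite[\S7]{Ve} and \cite[\S4]{ELMV}), the orbits $T(\A_f)g$ become equidistributed in the finite set $X/U$ as the discriminant of $L$ grows. (The only obstruction is that $\eta\circ\nr$ could be trivial on $U$, and this happens for finitely many $L$.) So for all but finitely many $L$, every $U$-orbit in $X$ contains a zero of $\Phi$. Proposition \ref{prop-smooth} then gives $|\Phi(x)|<\osc(\Phi)$ for all $x$. This is impossible, since $\osc(\Phi)\le\max|\Phi|$.
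\end{proof}

\section{Nonvanishing mod $p$ for all forms}\label{sec-all}

Assume the hypotheses of Theorem \ref{thm-all}. Let $D$ be ramified exactly at $\N_0\infty$. Let $U^p$ come from an Eichler order of level $\N_1$ which contains $\OF_L$. We identify its completion at $\fl$ with $M_2(\OF)$, compatibly with Section \ref{sec-unif}, and arrange that $\prod_{v|p}T(F_v)=T_p$.

Let $\m\subset\TT$ correspond to $\bar\rho$, and put $V=\cA(k)[\m]$. For $\varepsilon=(\varepsilon_v)\in\{\pm1\}^d$, let $V^\varepsilon$ be the space of $T_p$-invariant vectors on which the element $j$ at each $v|p$ acts by $\varepsilon_v$.

\subsection{Multiplicity one}

\begin{proposition}\label{prop-mult}
We have $\dim V^\varepsilon\le1$ for every $\varepsilon$.
\end{proposition}

\begin{proof}
The finite subgroups of $G(F)$ have order prime to $p$. Hence, for a smooth or algebraic $\cO$-lattice representation $\Lambda$ of an open subgroup of $K_p$, forms with coefficients in $\Lambda\otimes k$ lift to forms with coefficients in $\Lambda$.

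Fix $v|p$. By (H3) and Proposition \ref{prop-lg}, $V$ lies in a generic block $\B$ for $G(F_v)$ and is killed by $\m_\B$. Each irreducible object of $\B$ contains a weight
\[ \sigma=\Sym^s\otimes{\det}^a,\qquad 0\le s\le p-3,\quad s+2a\equiv0\bmod p-1 \]
\cite{BL,Br}. This weight is the reduction of $\Sym^s\otimes\det^{-s/2}$ or of a quadratic twist of it.

We claim that the $G(F_v)$-socle of $V$ is isotypic. This is clear if $\bar\rho_v$ is irreducible, so let it be reducible. Suppose $\sigma$ occurs in $V$. Then a twist of $\bar\rho_v$ has a crystalline lift whose Hodge--Tate weights differ by $s+1\le p-2$. By Fontaine--Laffaille theory, $\bar\rho_v$ has a subcharacter equal to $\omega^{a+s+1}$ on inertia. By (H3) there is only one subcharacter, so the parity of $a$ is determined by $\bar\rho_v$. On the other hand, $\sigma\subset\tau_i$ implies $\chi_i(-1)=(-1)^a$. So \eqref{eq-odd} shows that only one $\tau_i$ embeds in $V$, which proves the claim.

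For each $v|p$, choose such a weight $\sigma_v$ in the irreducible constituent of the socle, and a nonzero vector in $\sigma_v$. Let $A_v$ be the corresponding element given by Lemma \ref{lem-A} for the sign $\varepsilon_v$. The actions at different places commute. Hence $\prod_vA_v$ injects $V^\varepsilon$ into $\Hom_{K_p}(\bigotimes\sigma_v,V)$.

It remains to see that this last space has dimension at most one. This is Diamond's argument \cite{Di}. Let $\Lambda$ be the lift of $\bigotimes\sigma_v$ described above, and let $M$ be the $\cO$-dual of $\Hom_{K_p}(\Lambda,\cA(\cO))_\m$. Our space is dual to $M/\m M$.

By (H1), Taylor--Wiles patching in the form of \cite[\S3]{Ki} applies. It realizes $M$ as the specialization of a maximal Cohen--Macaulay module over a power series ring over the completed tensor product of the local lifting rings. These rings are formally smooth, by (H2) at $v|\N$ and by Fontaine--Laffaille theory \cite[\S2.4.1]{CHT} at $v|p$. So the patched module is free, and $M$ is free over its Hecke algebra. Every representation contributing to $M$ has prime-to-$p$ conductor exactly $\N$, since $\bar\rho$ does. It therefore contributes with multiplicity one, and $M$ has rank at most one.
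\end{proof}

\subsection{Proof of Theorem \ref{thm-all}}

Let $\pi\in\mathcal F(\bar\rho)$. For $v|p$ the exponent $c(\pi_v)$ is even, so $\pi_v$ has a unique $T(F_v)$-invariant line \cite{Tu}. Hence $\pi'$ contains a unique line of vectors $\phi$ fixed by $U^p$ and by $T(F_v)$ for all $v|p\infty$. The element $j$ at each $v|p$ acts on $\hat\phi$ by a sign $\varepsilon_v$, which is $(-1)^{k_v-1}$ if $\pi_v$ is unramified. Normalize $\phi$ by $\max|\hat\phi|=1$.

Let $\cP$ be the quotient of $T(F)\bs T(\A_f)$ by the image of $\prod_{v\ne\fl}\OF_{L_v}^\times$. For a character $\Omega$ of $\cP$ with $c(\Omega_\fl)=n\ge1$, put
\begin{equation}\label{eq-period}
P(\pi,\Omega)=\sum_{t\in\cP/Z_n}\hat\phi(tg_n)\Omega(t)^{-1}.
\end{equation}
If $P(\pi,\Omega)\neq0$, then $L(1/2,\pi_L\otimes\Omega)\ne0$.

By Proposition \ref{prop-mult}, the reduction of $\hat\phi$ is a nonzero multiple of one of at most $2^d$ fixed functions $\Psi\in V$. This gives the congruences stated after Theorem \ref{thm-all}. It also reduces the theorem to the following claim: for each of these $\Psi$, the sum \eqref{eq-period} formed with $\Psi$ is nonzero in $\bar\F_p$ for large $n$. We prove the claim by Vatsal's method \cite{Va3}.

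Write $\cP=\Delta_1\times\Z_\ell$ with $\Delta_1$ finite. Enlarge $k$ so that it contains the values of all mod $p$ characters of $\Delta_1$. The image of $\Gal(\bar\F_p/k)$ in $\Z_\ell^\times$ contains $1+\ell^r\Z_\ell$ for some $r$. Suppose the sum vanishes for some $\Omega$ with $n$ large. By \eqref{eq-conj}, it vanishes for $\Omega\chi$ for every character $\chi$ of the $\ell$-group $\cP/\Delta_1Z_{n-r}$. Fourier inversion gives
\begin{equation}\label{eq-rel2}
\sum_{t\in\Delta_1\times Z_{n-r}/Z_n}\Omega(t)^{-1}\Psi(stg_n)=0\qquad\text{for all }s\in T(\A_f).
\end{equation}

The kernel of $\Delta_1\to\Delta$ is an elementary $2$-group. It is generated by uniformizers $\varpi_{L_v}$ at the places $v\ne\fl$ which ramify in $L$. Put
\[ \Psi'=e_\psi\prod_v\big(1+\Omega(\varpi_{L_v})\varpi_{L_v}\big)\Psi , \]
the product being over these places. The level of $\Psi'$ does not depend on $n$. By \eqref{eq-unip}, relation \eqref{eq-rel2} becomes $\sum_{\delta\in R}\Omega(\delta)^{-1}\Psi'(\delta sg_n)=0$. So $\Psi'\cdot1_{X_n}$ is $G^1$-invariant, by Lemma \ref{lem-cv}. Since $\bar\rho\not\cong\bar\rho\otimes\eta$ by (H1), the function $\Psi'$ is itself $G^1$-invariant. A nonzero $G^1$-invariant eigenfunction has a reducible Galois representation. Therefore $\Psi'=0$.

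To reach a contradiction, let $\Theta\neq0$ be any smooth eigenfunction belonging to $\bar\rho$ which is fixed by $\PGL_2(\OF_v)$, for some $v\nmid p\N$. Then $\Theta$ is fixed by no larger subgroup of $G(F_v)$. Indeed, such a subgroup contains the image of $\SL_2(F_v)$, and strong approximation would make $\Theta$ invariant under $G^1$. This has two consequences.
\begin{itemize}
\item If $v$ ramifies in $L$, then $(1\pm\varpi_{L_v})\Theta\ne0$, since $\varpi_{L_v}$ does not normalize $\PGL_2(\OF_v)$.
\item If $v=\fl$, then $e_\psi\Theta\ne0$. The diagonal units permute the primitive characters transitively. So $e_\psi\Theta=0$ would hold for all primitive $\psi$, and $\Theta$ would be fixed by $\mathbf n(\fl^{-1})$.
\end{itemize}
Applying these one place at a time gives $\Psi'\ne0$. This contradiction completes the proof. \qed

\end{document}
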